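\documentclass{article}
\usepackage{mathptmx,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title{Spectral rigidity of Platonic surfaces \\ and a converse to Sunada}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
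\noindent A Platonic surface of type $\{q,r\}$ is a closed hyperbolic surface that normally covers the $(2,q,r)$ triangle orbifold. Hurwitz surfaces are those of type $\{3,7\}$. We prove that every Platonic surface is determined up to isometry by its Laplace spectrum, among all closed orientable Riemannian manifolds, unless its type is $\{n,n\}$, $\{n,2n\}$, $\{n,4n\}$ with $n$ odd, or one of finitely many others. No congruence condition is imposed. For the types $\{3,r\}$ the only excluded values of $r$ are the eleven arithmetic ones. We deduce this from a converse to Sunada's theorem: every manifold isospectral to a surface covering one of these orbifolds, normally or not, covers the same orbifold and comes from an almost conjugate subgroup. The proof compares the length of a closed geodesic with a Galois conjugate of that length. As applications, the Fermat curves and the compact modular curves $X(N)$ are spectrally rigid with a few listed exceptions, and we obtain an explicit spectrally rigid surface in every genus $g\geq 9$.
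\end{abstract}

\section{Introduction}

Closed Riemannian manifolds are called \textbf{isospectral} when their Laplacians have the same eigenvalues, counted with multiplicity. Following \cite{KM}, we call a closed orientable Riemannian manifold \textbf{spectrally rigid} if every closed orientable Riemannian manifold isospectral to it is isometric to it. Hyperbolic surfaces that are not rigid were constructed by Vign\'eras \cite{Vigneras} from quaternion orders, and by the method of Sunada \cite{Sunada} from almost conjugate subgroups; see \cite{Buser}. It is not known whether isospectral hyperbolic surfaces must be commensurable, although Reid \cite{Reid92} proved this for arithmetic surfaces. Pesce \cite{Pesce} obtained a converse to Sunada's theorem for generic metrics. Wolpert \cite{Wolpert} showed that the surfaces that are not rigid lie in a proper analytic subset of Teichm\"uller space (see also \cite{BLS}), but this does not decide the matter for any given surface.

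It is natural to begin with the most symmetric surfaces. Let $q,r\geq 3$ be integers with $1/q+1/r<1/2$. Let $W(q,r)$ be the symmetry group of the tiling of $\HH^2$ by regular $q$--gons meeting $r$ at a vertex, and let $\Delta(2,q,r)$ be its orientation preserving subgroup. A \textbf{Platonic surface} of \textbf{type} $\{q,r\}$ is the quotient of $\HH^2$ by a torsion free normal subgroup of finite index in $\Delta(2,q,r)$. These are the surfaces of the regular maps, and the Hurwitz surfaces are those of type $\{3,7\}$. Reid \cite[Question 7.4]{Reid14} asked the following for that type.

\begin{question}
Is every Platonic surface spectrally rigid?
\end{question}

Katz and McReynolds \cite{KM} proved that the principal congruence Hurwitz surfaces are rigid, as part of a converse to Vign\'eras's construction. Their method reads congruence conditions off the traces, so it needs a group that is both arithmetic and congruence. Philippe \cite{Philippe} showed that the length spectrum distinguishes the groups $\Delta(2,q,r)$ from one another. Our main result answers the question for all normal subgroups, and for almost all types.

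We call the type $\{q,r\}$ \textbf{admissible} if, possibly after exchanging $q$ and $r$, there is an integer $j$ such that:
\begin{enumerate}
\item[(H1)] $j$ is prime to $r$ and $j\equiv\pm1 \bmod \gcd(q,r)$.
\item[(H2)] $1<j<r\left(\frac12-\frac1q\right)$.
\end{enumerate}
Two subgroups of finite index in a group $W$ are \textbf{almost conjugate} if every element of $W$ fixes equally many cosets of the one and of the other.

\begin{theorem}\label{thm:A}
Let $\{q,r\}$ be admissible and let $\Gamma\leq\Delta(2,q,r)$ be torsion free of finite index. A closed orientable Riemannian manifold is isospectral to $\Gamma\backslash\HH^2$ if and only if it is isometric to $\Lambda\backslash\HH^2$ for a subgroup $\Lambda$ of $W(q,r)$ that is almost conjugate to $\Gamma$.
\end{theorem}

\begin{theorem}\label{thm:B}
Every Platonic surface of admissible type is spectrally rigid. Apart from the types $\{n,n\}$, $\{n,2n\}$, and $\{n,4n\}$ with $n$ odd, all but finitely many types are admissible.
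\end{theorem}

For $q=3$ and $q=4$ the exceptions are exactly the arithmetic types in Takeuchi's list \cite{Takeuchi}.

\begin{corollary}\label{cor:types}
Every Platonic surface of type $\{3,r\}$ with $r\notin\{7,8,9,10,11,12,14,16,18,24,30\}$ is spectrally rigid. So is every Platonic surface of type $\{4,r\}$ with $r\notin\{5,6,7,8,10,12,18\}$.
\end{corollary}

\begin{corollary}\label{cor:curves}
The following compact Riemann surfaces, with their hyperbolic metrics, are spectrally rigid.
\begin{enumerate}
\item The modular curve $X(N)$, for $N\geq 13$ and $N\neq 14,16,18,24,30$.
\item The Fermat curve $x^n+y^n=z^n$, for $n\geq 10$ and $n\neq 12,15$.
\item The genus $g$ curve $y^2=x^{2g+2}-1$, for $g\geq 6$ and $g\neq 8$.
\end{enumerate}
\end{corollary}

The type $\{3,7\}$ is not admissible, and we do not settle Reid's question for non-congruence Hurwitz surfaces.

The difficulty in Theorem \ref{thm:A} is that a length need not single out a geodesic. For some of these groups, $\Delta(2,3,13)$ among them, the mean multiplicity of a length grows exponentially \cite{BCDT}. We isolate geodesics by means of an extremal problem that depends only on their lengths. Fix a field automorphism $\sigma$ of $\CC$ and a number $c>0$. For a hyperbolic element $\gamma\in\PSL(2,\RR)$ of translation length $\ell(\gamma)$, put
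\begin{align*}
\ell^\sigma(\gamma)=\Big|\log\big|\sigma(e^{\ell(\gamma)})\big|\Big|, \qquad \Phi(\gamma)=c\,\ell(\gamma)-\ell^\sigma(\gamma).
\end{align*}
We call $\Phi(\gamma)$ the \textbf{defect} of $\gamma$.

\begin{definition}
A cocompact Fuchsian group $\Gamma$ has a \textbf{Galois gap} if $\sigma$, $c$ and a number $\delta>0$ can be chosen so that:
\begin{enumerate}
\item[\textup{(G1)}] Every hyperbolic element of $\Gamma$ has defect $0$ or defect at least $\delta$.
\item[\textup{(G2)}] The set $\LL$ of axes of the elements of defect $0$ is a nonempty finite union of $\Gamma$--orbits, and the lengths of these elements are rational multiples of one another.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:C}
Let $\Gamma$ be a torsion free cocompact Fuchsian group with a Galois gap, and let $W$ be the group of isometries of $\HH^2$ that preserve $\LL$. Then $\Gamma$ has finite index in $W$. A closed orientable Riemannian manifold is isospectral to $\Gamma\backslash\HH^2$ if and only if it is isometric to $\Lambda\backslash\HH^2$ for a subgroup $\Lambda$ of $W$ that is almost conjugate to $\Gamma$.
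\end{theorem}

We show in \S\ref{sec:tilings} that the triangle groups of admissible type have a Galois gap. That Galois conjugation shortens lengths in triangle groups follows from the modular embeddings of Cohen and Wolfart \cite{CW}; we need the best constant and its equality case. Maximizing a ratio of lengths is an idea of Thurston \cite{Thurston}, developed by Gu\'eritaud and Kassel \cite{GK}. The closing argument in Lemma \ref{lemma:shapes} and the cancellation of boundary terms in \S\ref{sec:tilings} are of a kind familiar from ergodic optimization \cite{Bochi}. In such problems the maximum need not be attained on a periodic orbit \cite{BM}, which is why an explicit inequality is required.

\section{Geometric and spectral preliminaries}\label{sec:prelim}

\subsection{Hyperbolic geometry}

A \textbf{line} is a complete geodesic, and an \textbf{axis} of a Fuchsian group is the axis of one of its hyperbolic elements. Two axes of a Fuchsian group that share an endpoint coincide. In a cocompact group the orbit of an axis is locally finite. Two oriented lines are $\epsilon$--\textbf{close} if their corresponding endpoints are within $\epsilon$ in a fixed visual metric. The \textbf{foot} of a point on a line is its nearest point on that line. We lift elements to $\SL(2,\RR)$ when we take traces.

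Applying $\sigma$ to matrix entries gives a homomorphism $\PSL(2,\RR)\to\PSL(2,\CC)$, and $\ell^\sigma(\gamma)$ is the translation length of $\sigma(\gamma)$ in $\HH^3$. We have $\Phi(\gamma^n)=|n|\Phi(\gamma)$. Hence if $\Gamma$ has a Galois gap, so does every group commensurable with $\Gamma$, with the same $\sigma$, $c$ and $\LL$.

We use the closing lemma in the following form.

\begin{lemma}\label{lemma:closing}
Let $o\in\HH^n$ with $n\in\{2,3\}$, let $\mathcal{K}$ be a compact set of oriented lines, and let $\epsilon>0$. There is $\eta>0$ with the following property. Let $L_1,L_2\in\mathcal{K}$ be $\eta$--close, and let $g$ be an orientation preserving isometry with $gL_2=L_1$. Suppose that $g$ carries the foot of $o$ on $L_2$ to the point at distance $t\geq 1$ ahead of the foot of $o$ on $L_1$. Then the translation length of $g$ is within $\epsilon$ of $t$, and its axis is $\epsilon$--close to $L_1$.
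\end{lemma}

\begin{proof}
Write $g=\alpha\beta$, where $\beta$ is near the identity and carries $L_2$ to $L_1$ and foot to foot. In a basis adapted to $L_1$ we have $\alpha=\diag(\lambda,\lambda^{-1})$ with $|\lambda|=e^{t/2}$. So $\lambda^{-1}g$ is near $\diag(1,\lambda^{-2})$, whose eigenvalues are uniformly separated. The eigenvalues and eigenvectors of these two matrices are therefore close.
\end{proof}

\subsection{Spectra}

\begin{theorem}[{\cite[\S E.IV]{BGM}, \cite{Huber}; see also \cite[\S 5]{KM}}]\label{thm:huber}
A closed orientable Riemannian manifold isospectral to a closed orientable hyperbolic surface is a hyperbolic surface with the same primitive length spectrum, counted with multiplicity.
\end{theorem}

\begin{theorem}[Sunada \cite{Sunada}]\label{thm:sunada}
Let $W$ be a discrete cocompact group of isometries of $\HH^2$. If $\Gamma$ and $\Lambda$ are almost conjugate in $W$, and $\Gamma$ is torsion free and preserves orientation, then the same holds for $\Lambda$, and $\Gamma\backslash\HH^2$ and $\Lambda\backslash\HH^2$ are isospectral.
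\end{theorem}

Let $\Delta$ be a cocompact Fuchsian group. For hyperbolic $y\in\Delta$, let $y_0$ generate its centralizer in $\Delta$. Let $\Gamma\leq\Delta$ be torsion free of finite index, and let $\chi$ be the permutation character of $\Delta$ on $\Delta/\Gamma$. The orbits of $\langle y_0\rangle$ on the cosets fixed by $y$ correspond to the conjugacy classes of $\Gamma$ contained in the class $[y]$ of $\Delta$. An orbit of size $e$ gives a closed geodesic whose primitive root has length $e\,\ell(y_0)$. Hence, for every $\ell>0$,
\begin{align}\label{eq:count}
\sum_{[y]:\ \ell(y)=\ell}\ell(y_0)\,\chi(y)=\sum_{C}\ell(C_0),
\end{align}
where $C$ runs over the oriented closed geodesics of length $\ell$ in $\Gamma\backslash\HH^2$ and $C_0$ is the primitive root of $C$. By Theorem \ref{thm:huber} the right side is a spectral invariant.

\section{A length inequality for regular tilings}\label{sec:tilings}

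This section proves the following.

\begin{theorem}\label{thm:gap}
If $\{q,r\}$ is admissible, then $\Delta(2,q,r)$ has a Galois gap.
\end{theorem}

The automorphism $\sigma$ replaces the tile by a smaller regular $q$--gon. We cut a closed geodesic into chords of tiles and follow each chord as the tile shrinks.

\subsection{Preliminary lemmas}

Let $\Pi$ be the Euclidean regular $q$--gon with center $0$ and sides of length $2$. Its inradius is $\varrho=\cot(\pi/q)$. A \textbf{chord} is a pair of points $X,Y$ on two different sides. Let $\omega\in[2\pi/q,\pi]$ be the angle between the outer normals of these sides. Let $s,t\in[-1,1]$ be the signed distances of $X,Y$ from the midpoints of their sides. Each is counted positively towards the other side along the shorter arc of $\partial\Pi$; if $\omega=\pi$, choose either arc. Put
\begin{align*}
\Sigma=s+t,\qquad \Theta=s^2+t^2,\qquad D=|X-Y|,\qquad D_\omega=2\varrho\sin(\omega/2).
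\end{align*}
Then
\begin{align}\label{eq:euclid}
D^2=D_\omega^2-2\varrho\,\Sigma\sin\omega+\Theta+2st\cos\omega .
\end{align}
Let $\omega_0$ be the largest value of $\omega$, which is $\pi$ for even $q$ and $\pi-\pi/q$ for odd $q$, and put $D_0=D_{\omega_0}$. A chord is \textbf{special} if $\omega=\omega_0$ and $s=t=0$.

For $0<\tau<1$, scale $\Pi$ by $\tau/\sqrt{1+\tau^2\varrho^2}$ and regard the result as a polygon $\Pi_\tau$ in the Klein model of $\HH^2$. The distance formula of that model shows that the hyperbolic length $d$ of a chord satisfies
\begin{align}\label{eq:w}
w:=\cosh d=P\left(1+\tfrac12\tau^2(D^2-\Theta)\right),\qquad P=\frac{1}{\sqrt{(1-\tau^2s^2)(1-\tau^2t^2)}} .
\end{align}
The same formula shows that the sides of $\Pi_\tau$ have length $2\operatorname{artanh}\tau$. Its angles $2\theta$ are therefore given by
\begin{align}\label{eq:angle}
\sin\theta=\sqrt{1-\tau^2}\,\cos(\pi/q).
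\end{align}
Let $d_0$ be the length of a special chord, so that $w_0:=\cosh d_0=1+\frac12\tau^2D_0^2$. A dot denotes $\tau\,\partial/\partial\tau$ with the chord fixed. We put
\begin{align*}
S=\dot d-\frac{\dot d_0}{d_0}\,d,\qquad U=P\,\frac{\tanh(d/2)}{\tanh(d_0/2)},\qquad z=\tfrac12(D_0^2-D^2+\Theta),
\end{align*}
and
\begin{align*}
R=\tfrac52\Theta+z=3\Theta+\tfrac12(D_0^2-D^2).
\end{align*}

\begin{lemma}\label{lemma:basic}
There is a continuous function $K=K(\tau)>0$ such that every chord satisfies
\begin{align*}
S\ \geq\ KU\left(\frac{5(P-1)}{P\tau^2}+z\right)\ \geq\ KUR .
\end{align*}
Moreover $w-1\geq\frac12\tau^2D^2$ and $U\geq\min(1,D/D_0)$.
\end{lemma}

\begin{proof}
If $D=0$, then $d=0$ for all $\tau$ and $S=U=0$, so assume $D>0$. Put $P_s=(1-\tau^2s^2)^{-1}$ and $P_t=(1-\tau^2t^2)^{-1}$. Differentiating \eqref{eq:w} gives
\begin{align*}
\dot w=(P_s+P_t)w-2P\geq 2P(w-1).
\end{align*}
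Hence $\dot d\geq 2P\tanh(d/2)$, with equality for a special chord. Regard $\psi=(d/2)\coth(d/2)$ as a function of $w\geq1$. Then
\begin{align}\label{eq:S-psi}
S\geq 2\tanh(d/2)\,\frac{P\psi(w_0)-\psi(w)}{\psi(w_0)},\qquad \psi'(w)=\frac{\sinh d-d}{\sinh 2d-2\sinh d}.
\end{align}
In the last fraction the quotients of corresponding Taylor coefficients are $1/(2^{2n+1}-2)$ for $n\geq1$. They decrease, so $\psi'$ is positive and decreases from $\psi'(1)=1/6$. Thus $\psi$ is concave and
\begin{align*}
\psi(w_0)-w_0\psi'(w_0)\geq\psi(1)-\psi'(1)=\tfrac56\geq5\psi'(w_0).
\end{align*}
Bounding $\psi(w)$ by the tangent line at $w_0$, we get
\begin{align*}
P\psi(w_0)-\psi(w)\geq\psi'(w_0)\big(5(P-1)+Pw_0-w\big).
\end{align*}
Since $Pw_0-w=P\tau^2z$, the first inequality follows from \eqref{eq:S-psi}, with $K=2\tau^2\tanh(d_0/2)\psi'(w_0)/\psi(w_0)$.

By the inequality of the means, $1/P\leq1-\frac12\tau^2\Theta$. This gives the second inequality. With \eqref{eq:w} it also gives $w-1\geq\frac12\tau^2D^2$. Finally $\tanh^2(d/2)=(w-1)/(w+1)$. So $U\geq1$ if $w\geq w_0$, and otherwise $U^2\geq(w-1)/(w_0-1)\geq D^2/D_0^2$.
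\end{proof}

For odd $q$ the quantity $S$ can be negative. The next lemma bounds it below by terms that will cancel between consecutive chords. Put $\kappa=\cos(\pi/q)\in[\frac12,1)$. Let $\varphi(s)=\kappa s(1-|s|)$ if $q$ is odd, and $\varphi=0$ if $q$ is even.

\begin{lemma}\label{lemma:chord}
Every chord satisfies $S\geq K(\varphi(s)+\varphi(t))$. The inequality is strict unless $D=0$ or the chord is special.
\end{lemma}

\begin{proof}
Put $G=\varphi(s)+\varphi(t)$. If $D=0$ or the chord is special, then $S=G=0$. Assume that neither holds, so that $U>0$. If $\Theta=0$, then $D<D_0$, so $R>0=G$ and we are done. Assume also that $\Theta>0$.

If $q$ is even, then $D^2\leq2|X|^2+2|Y|^2=D_0^2+2\Theta$. So $R\geq2\Theta>0$, and Lemma \ref{lemma:basic} applies.

Let $q$ be odd. Then $D_0^2=2\kappa^2/(1-\kappa)$, and for every $\omega$ we have $D_\omega\geq2\kappa\geq1$ and $\varrho\sin\omega\geq\kappa$. We record three estimates.

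First, $D$ is largest for given $s,t$ when $\omega=\omega_0$. Indeed $|X|$ and $|Y|$ depend only on $s,t$, and the angle from $X$ to $Y$ is $\omega-\zeta$, where $\zeta$ depends only on $s,t$ and $|\zeta|\leq2\pi/q$. This angle is nearest to $\pi$ for $\omega=\omega_0$, since the other values of $\omega$ are at most $\pi-3\pi/q$. So \eqref{eq:euclid} gives
\begin{align}\label{eq:zR}
z\geq\kappa(\Sigma+st)\geq-\kappa,\qquad R\geq\kappa\Sigma+\tfrac{5-\kappa}{2}\Theta+\tfrac\kappa2\Sigma^2 .
\end{align}
Second, projecting to the segment between the midpoints of the two sides gives
\begin{align}\label{eq:Dlower}
D\geq D_\omega-\Sigma\cos(\omega/2),\qquad\text{where } 0\leq\cos(\omega/2)\leq D_\omega/2 .
\end{align}
Third, if $2\kappa\leq E\leq D_0$ and $0\leq H\leq2\kappa$, then
\begin{align}\label{eq:EH}
\frac{E}{D_0}\Big(H+\tfrac12(D_0^2-E^2)\Big)-H=\frac{D_0-E}{D_0}\Big(\tfrac12E(D_0+E)-H\Big)\geq0 .
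\end{align}
Note also that $G=\kappa\Sigma-\kappa(s|s|+t|t|)\leq\kappa\Sigma+\kappa\Theta$.

\emph{Case 1: $\Sigma\geq0$.} Here $s|s|+t|t|\geq\Sigma^2/2$, so $G\leq\kappa\Sigma(1-\Sigma/2)$. By \eqref{eq:euclid},
\begin{align*}
R\geq2\Theta+\kappa\Sigma+\tfrac12(D_0^2-D_\omega^2)>0 .
\end{align*}
If $\Sigma=2$, then $UR>0=G$. Otherwise \eqref{eq:Dlower} gives $U\geq(1-\Sigma/2)D_\omega/D_0>0$. Then \eqref{eq:EH} with $E=D_\omega$ and $H=\kappa\Sigma$ gives $UR>(1-\Sigma/2)\kappa\Sigma\geq G$.

\emph{Case 2: $\Sigma<0$ and $D\leq D_0$.} Here $D\geq2\kappa$ by \eqref{eq:Dlower}, and $U\geq D/D_0$. So \eqref{eq:EH} with $E=D$ and $H=\kappa\Theta$ gives $UR\geq\kappa\Theta>G$.

\emph{Case 3: $\Sigma<0$ and $D>D_0$.} Here $w>w_0$ and $U\geq1$, and $R>G$ by \eqref{eq:zR}. If $R\geq0$, then $UR>G$. If $R<0$ and $5(P-1)+P\tau^2z\geq0$, then $S\geq0>KG$ by Lemma \ref{lemma:basic}.

It remains to treat $5(P-1)+P\tau^2z<0$. Then $R<0$ and $-\kappa\leq z<0$. It follows that $P-1\leq\tau^2|z|/4$ and $P\leq5/4$. Hence
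\begin{align*}
w-w_0=(P-1)w_0+P\tau^2|z|\leq\tau^2|z|\left(\tfrac32+\tfrac18D_0^2\right).
\end{align*}
As $w>w_0$, we obtain
\begin{align*}
U\leq P\sqrt{\frac{w-1}{w_0-1}}\leq P+P|z|\left(\frac{3}{2D_0^2}+\frac18\right)\leq1+|z|\left(\frac12+\frac{2}{D_0^2}\right)\leq1+\frac{5|z|}{8\kappa^2}.
\end{align*}
The last step uses $\kappa^2/2+1-\kappa\leq5/8$. Since $R<0$, we have $|R|\leq|z|$ and $\Theta\leq\frac25|z|$. By \eqref{eq:zR}, $|z|\leq\kappa|\Sigma|+\Theta/2$, and so $|z|\leq\frac54\kappa|\Sigma|$. Therefore $(U-1)|R|\leq\Sigma^2$. Using \eqref{eq:zR} and $\Sigma^2\leq2\Theta$, we conclude that
\begin{align*}
UR\geq R-\Sigma^2\geq\kappa\Sigma+\tfrac{1+\kappa}{2}\Theta>G. &\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

Let $j$ satisfy (H1) and (H2), and write $W=W(q,r)$ and $\Delta=\Delta(2,q,r)$.

\emph{Step 1: the conjugate tile.} By (H1) and the Chinese remainder theorem, there is an automorphism $\sigma$ of $\CC$ with $\sigma(e^{2\pi i/r})=e^{2\pi ij/r}$ and $\sigma(e^{2\pi i/q})=e^{\pm2\pi i/q}$. By (H2) and \eqref{eq:angle}, there are $0<\tau_-<\tau_+<1$ such that $\Pi_{\tau_+}$ has angles $2\pi/r$ and $\Pi_{\tau_-}$ has angles $2\pi j/r$.

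The group $W$ is generated by the reflections in the sides of a triangle of the barycentric subdivision of $\Pi_{\tau_+}$. The corresponding triangle in $\Pi_{\tau_-}$ has angles $\pi/2$, $\pi/q$ and $j\pi/r$. Its reflections satisfy the Coxeter relations of $W$, so they define a homomorphism $\rho$ from $W$ to the isometry group of $\HH^2$. The scaling $\Pi_{\tau_+}\to\Pi_{\tau_-}$ extends to a continuous $\rho$--equivariant map $f\colon\HH^2\to\HH^2$.

For a triangle with angles $\pi/2,\pi/q,\theta$, the trace on $\RR^{2,1}$ of a given word in the three reflections is an integer polynomial in $4\cos^2(\pi/q)$ and $4\cos^2\theta$. This is because the Coxeter graph is a tree. So the trace of $\rho(\gamma)$ is $\sigma(1+2\cosh\ell(\gamma))$ for hyperbolic $\gamma\in\Delta$. Hence $\ell^\sigma(\gamma)$ is the translation length of $\rho(\gamma)$. Put $c=d_0(\tau_-)/d_0(\tau_+)$.

\emph{Step 2: the special lines.} Let $\LL$ be the set of lines that contain a special chord of a tile. It is a single $W$--orbit. The half turn about the midpoint of a side carries a special chord ending there to a special chord of the next tile, so each line of $\LL$ is a union of special chords. Let $\gamma$ be the product of the half turns about the two ends of a special chord. Then $\ell(\gamma)=2d_0(\tau_+)$ and $\ell^\sigma(\gamma)=2d_0(\tau_-)$. So the elements with axis in $\LL$ have defect $0$, and their lengths are rational multiples of $d_0(\tau_+)$. It remains to bound the defect of every other element away from $0$.

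\emph{Step 3: cutting an axis into chords.} Let $\gamma\in\Delta$ be hyperbolic with axis $L\notin\LL$. A curve at small constant distance to the left of $L$ avoids the vertices. It crosses a $\gamma$--periodic sequence of tiles, entering and leaving each through different sides. Letting the distance tend to $0$, we get points $p_i$ in order along $L$, with $p_{i+N}=\gamma p_i$, such that $(p_i,p_{i+1})$ is a chord of the $i$th tile. Let $s_i,t_i$ be its parameters at $p_i,p_{i+1}$. Let $F(\tau)$ be the sum of the lengths in $\Pi_\tau$ of $N$ consecutive chords. Then
\begin{align}\label{eq:F}
F(\tau_+)=\ell(\gamma),\qquad F(\tau_-)\geq d\big(f(p_0),\rho(\gamma)f(p_0)\big)\geq\ell^\sigma(\gamma).
\end{align}

We claim that $\varphi(t_{i-1})+\varphi(s_i)\geq0$. We may assume that $q$ is odd. Both parameters describe the point $p_i$, so $t_{i-1}=\pm s_i$. As $\varphi$ is odd and is nonnegative on $[0,1]$, we need only exclude $t_{i-1}=s_i<0$. In that case the two chords define the same positive direction on the side containing $p_i$. The perpendicular bisector of this side leaves each of the two tiles at a vertex. Hence $p_{i-1}$ and $p_{i+1}$ lie in the closed half plane on its positive side, while $p_i$ does not. This contradicts convexity and proves the claim. Summing over a period, we get
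\begin{align}\label{eq:telescope}
\sum_iS_i\geq\sum_i\big(S_i-K\varphi(s_i)-K\varphi(t_i)\big),
\end{align}
where $S_i$ is the value of $S$ on the $i$th chord. Every term on the right is nonnegative by Lemma \ref{lemma:chord}.

\emph{Step 4: the gap.} Fix a small $\epsilon>0$, depending only on $q$ and $r$. Call a chord \textbf{nearly special} if $\omega=\omega_0$ and $|s|,|t|<\epsilon$. Suppose that all chords of $L$ were nearly special. Two special chords that meet at the midpoint of a side from opposite tiles are either collinear or make a fixed angle. So the special chords near those of $L$ would form a line of $\LL$ at bounded distance from $L$. This line would equal $L$, contrary to assumption.

A chord with $D<\epsilon$ lies near a vertex, and consecutive such chords lie near the same vertex. So $L$ has a chord with $D\geq\epsilon$. The chord following a nearly special chord also has $D\geq\epsilon$. Hence $L$ has a chord with $D\geq\epsilon$ that is not nearly special.

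The chords with these two properties form a compact set. By Lemma \ref{lemma:chord}, there is $\delta_1>0$, independent of $\gamma$, such that the corresponding term of \eqref{eq:telescope} is at least $\delta_1$ for all $\tau\in[\tau_-,\tau_+]$. Now $\tau\,\partial(F/d_0)/\partial\tau=\sum_iS_i/d_0$. So \eqref{eq:F} gives
\begin{align*}
\Phi(\gamma)\geq d_0(\tau_-)\left(\frac{F(\tau_+)}{d_0(\tau_+)}-\frac{F(\tau_-)}{d_0(\tau_-)}\right)\geq d_0(\tau_-)\int_{\tau_-}^{\tau_+}\frac{\delta_1\,d\tau}{\tau\,d_0(\tau)}>0 .
\end{align*}
The right side does not depend on $\gamma$. \qed

\section{Geodesics of bounded defect}\label{sec:defect}

In this section $\sigma$ and $c$ are fixed. If $\Gamma$ has a Galois gap, then by (G2) there is a number $\ell_0>0$ such that the translation by $\ell_0$ along every line of $\LL$ belongs to $\Gamma$. We call $\ell_0$ a \textbf{period} of $\Gamma$. Given $\ell_0$, put $\lambda=e^{\ell_0/2}$. For an oriented line $L$ and $u\in\RR$, let $a_L^u$ be the translation by $u\ell_0$ along $L$, lifted with eigenvalues $\lambda^{\pm u}$.

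\subsection{Shapes}

Elements of bounded defect wind around boundedly many lines of $\LL$ and do little else.

\begin{lemma}\label{lemma:shapes}
Let $\Gamma$ have a Galois gap and a period $\ell_0$, and let $B>0$. There are finitely many tuples $(A_1,\dots,A_l;h)$, with $l\geq0$, $A_i\in\LL$ and $h\in\Gamma$, such that every hyperbolic $y\in\Gamma$ with $\Phi(y)\leq B$ is conjugate in $\Gamma$ to
\begin{align*}
a_{A_1}^{m_1}\cdots a_{A_l}^{m_l}h
\end{align*}
for one of these tuples and some $m\in\ZZ^l$.
\end{lemma}

We call these tuples \textbf{shapes}.

\begin{proof}
Let $o\in\HH^2$ and $o'\in\HH^3$ be the standard base points. Put $|g|=d(o,go)$ and $|g|'=d(o',\sigma(g)o')=2\log\|\sigma(g)\|$. The constants below may depend on $\Gamma$ and $B$, but not on $y$. There are finitely many conjugacy classes of bounded length, so we may assume that $\ell(y)$ is large. Then $\ell^\sigma(y)\geq c\ell(y)-B$ is large too.

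\emph{Step 1: a bound for all elements.} Choose four elements $b\in\Gamma$ that span $\operatorname{M}(2,\RR)$. Their images under $\sigma$ span $\operatorname{M}(2,\CC)$, so $\|\sigma(g)\|$ is at most a constant times $\max_b|\tr\sigma(bg)|$. By (G1), $|\tr\sigma(bg)|\leq2e^{c|bg|/2}$; this also holds if $bg$ has finite order. Hence
\begin{align}\label{eq:allg}
|g|'\leq c|g|+C_1\qquad\text{for all } g\in\Gamma .
\end{align}

\emph{Step 2: following both axes.} Let $L$ and $L'$ be the oriented axes of $y$ and $\sigma(y)$. Fix a large constant $T$. Choose equally spaced points $p_i$ on $L$, with spacing between $T$ and $2T$ and with $p_{i+N}=yp_i$. Choose $g_i\in\Gamma$ with $g_{i+N}=yg_i$ and with $d(g_io,p_i)$ at most the diameter of $\Gamma\backslash\HH^2$.

By \eqref{eq:allg}, $\sigma(y)$ moves $\sigma(g_i)o'$ by at most $c\ell(y)+C_2\leq\ell^\sigma(y)+B+C_2$. A point at distance $\xi$ from $L'$ is moved by a distance $d$ with $\sinh(d/2)\geq\cosh\xi\,\sinh(\ell^\sigma(y)/2)$. So $\sigma(g_i)o'$ is at bounded distance from $L'$. Thus the pairs of oriented lines
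\begin{align*}
v_i=\big(g_i^{-1}L,\ \sigma(g_i)^{-1}L'\big)
\end{align*}
lie in a compact set that is independent of $y$ and $T$. Note that $v_{i+N}=v_i$.

Let $t_i$ and $t_i'$ be the positions of the feet of $g_io$ on $L$ and of $\sigma(g_i)o'$ on $L'$. Then $t_{i+N}=t_i+\ell(y)$ and $t'_{i+N}=t_i'+\ell^\sigma(y)$. By \eqref{eq:allg}, $t'_{i+N}-t'_{i+1}\leq c(t_{i+N}-t_{i+1})+C_3$, where $C_3$ is independent of $T$. Therefore
\begin{align*}
t'_{i+1}-t'_i\geq c(t_{i+1}-t_i)-B-C_3 .
\end{align*}
We fix $T$ so large that $t_{i+1}-t_i\geq1$ and $t'_{i+1}-t_i'\geq1$. The elements $g_i^{-1}g_{i+1}$ then lie in a fixed finite set.

\emph{Step 3: closing.} Let $\epsilon>0$ be small, with $(c+1)\epsilon<\delta/2$. Call an index $i$ \textbf{good} if $g_i^{-1}L$ is $\epsilon$--close to a line $\Lambda_i\in\LL$, suitably oriented, and \textbf{bad} otherwise. Partition the compact set of Step 2 into finitely many cells, so small that Lemma \ref{lemma:closing} applies in both factors to any two points of a cell.

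Suppose that $i_1<\dots<i_k<i_{k+1}=i_1+N$ are bad indices whose pairs $v_i$ lie in one cell. Put $y_\nu=g_{i_\nu}^{-1}g_{i_{\nu+1}}$. By Lemma \ref{lemma:closing}, $y_\nu$ is hyperbolic with axis $\epsilon$--close to $g_{i_\nu}^{-1}L$, and
\begin{align*}
\Phi(y_\nu)\leq c(t_{i_{\nu+1}}-t_{i_\nu})-(t'_{i_{\nu+1}}-t'_{i_\nu})+\delta/2 .
\end{align*}
As $i_\nu$ is bad, the axis of $y_\nu$ is not in $\LL$, so $\Phi(y_\nu)\geq\delta$. Summing over $\nu$ gives $k\delta\leq B+k\delta/2$. So the number of bad indices modulo $N$ is bounded.

\emph{Step 4: the runs of good indices.} By local finiteness the lines $\Lambda_i$ lie in a fixed finite set. If $i$ and $i+1$ are good, then $g_i^{-1}g_{i+1}\Lambda_{i+1}$ and $\Lambda_i$ also lie in a fixed finite set, and both are near $g_i^{-1}L$. For small $\epsilon$ they are therefore equal. So if $i,\dots,i'$ are all good, then $g_i^{-1}g_{i'}$ carries $\Lambda_{i'}$ to $\Lambda_i$. It is then a power of $a_{\Lambda_i}$ times an element of a fixed finite set.

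Thus $g_0^{-1}yg_0=\prod_{i=0}^{N-1}g_i^{-1}g_{i+1}$ is a product of boundedly many such powers and elements of a fixed finite set. Moving the latter to the right by conjugation gives the required form.
\end{proof}

\subsection{Chains of translations}

Let $x\in\SL(2,\RR)$, let $L_1,\dots,L_k$ be oriented lines, and put $L_{k+1}=xL_1$. Write $Z(u)=\diag(\lambda^u,\lambda^{-u})$. Choose $E_i\in\SL(2,\RR)$ with $a_{L_i}^u=E_iZ(u)E_i^{-1}$, and put $E_{k+1}=xE_1$ and $\beta_i=E_i^{-1}E_{i+1}$. Indexing rows and columns by $\pm1$, and reading the indices of $\varepsilon$ modulo $k$, we have
\begin{align}\label{eq:expansion}
\tr\big(a_{L_1}^{u_1}\cdots a_{L_k}^{u_k}x\big)=\sum_{\varepsilon\in\{\pm1\}^k}\lambda^{\varepsilon\cdot u}\prod_{i=1}^k(\beta_i)_{\varepsilon_i\varepsilon_{i+1}} .
\end{align}
The chain is \textbf{reduced} if $L_i$ and $L_{i+1}$ have no common endpoint for $1\leq i\leq k$. Equivalently, no entry of any $\beta_i$ vanishes. For axes of a Fuchsian group this just means that $L_i\neq L_{i+1}$ as unoriented lines. The next lemma says that the function \eqref{eq:expansion} determines a reduced chain.

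\begin{lemma}\label{lemma:chains}
Let $(L_1,\dots,L_k;x)$ be a reduced chain with $k\geq4$. Let $L_1',\dots,L_l'$ be axes of a Fuchsian group, let $y$ be an element of that group, and let $f_1,\dots,f_l$ be rational linear forms on $\RR^k$. Suppose that, for a fixed sign,
\begin{align}\label{eq:identity}
\tr\big(a_{L_1}^{u_1}\cdots a_{L_k}^{u_k}x\big)=\pm\tr\big(a_{L_1'}^{f_1(u)}\cdots a_{L_l'}^{f_l(u)}y\big)\qquad\text{for all } u\in\RR^k .
\end{align}
Then there is an isometry $g$ of $\HH^2$ such that $gxg^{-1}=y^{\pm1}$ in $\PSL(2,\RR)$, and such that every $gL_i$ is the image of some $L_j'$ under a power of $y$.
\end{lemma}

\begin{proof}
The right side is unchanged if we move its first factor to the end of the chain, replacing $L_1'$ by $yL_1'$. It is also unchanged if we reverse the order and the orientations of the lines and replace $y$ by $y^{-1}$. We use both operations freely.

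\emph{Step 1: Newton polytopes.} Delete the factors with $f_j=0$, merge cyclically adjacent factors along the same line, and repeat. The left side has Newton polytope $[-1,1]^k$, so at least $k$ factors always remain. We may therefore assume that the second chain is reduced and that every $f_j$ is nonzero. Let $E_j'$ and $\beta_j'$ be its matrices.

Each vertex of the zonotope $\sum_j[-f_j,f_j]$ comes from a unique sign vector in \eqref{eq:expansion}, whose coefficient is nonzero. So this zonotope is the Newton polytope of the right side, and it equals the cube. Hence each $f_j$ is parallel to an edge of the cube. After reversing some of the lines $L_j'$, we have a partition of the indices into sets $J_1,\dots,J_k$ with
\begin{align*}
f_j=\alpha_ju_i\quad(j\in J_i),\qquad \alpha_j>0,\qquad \sum_{j\in J_i}\alpha_j=1 .
\end{align*}

\emph{Step 2: the sets $J_i$ are intervals.} Fix $i$ modulo $k$. Keep only the terms of \eqref{eq:identity} on the face of the cube where all coordinates other than the $i$th and $(i+1)$st equal $1$. Up to a monomial factor and a rescaling of the variables, the left side becomes $1+X+Y+\nu XY$. Here
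\begin{align*}
\nu=\frac{(\beta_i)_{++}(\beta_i)_{--}}{(\beta_i)_{+-}(\beta_i)_{-+}}\neq0,1 .
\end{align*}
For every $n\geq1$ the polynomial $(1+\nu X^n)Y^n+(1+X^n)$ is irreducible over $\CC$, by Eisenstein's criterion at a root of $1+X^n$. So the left side remains irreducible when rational exponents are allowed.

On the right side the signs at all indices outside $J_i\cup J_{i+1}$ are fixed. The sum therefore splits as a product with one factor for each maximal cyclic interval in $J_i\cup J_{i+1}$. No factor is a monomial, since its extreme coefficients are nonzero. So $J_i\cup J_{i+1}$ is a single cyclic interval.

As $k\geq4$, the intervals $J_{i-1}\cup J_i$ and $J_i\cup J_{i+1}$ do not cover all indices. Their intersection $J_i$ is therefore an interval, and it is adjacent to $J_{i+1}$. Using the two operations above, we may assume that $J_1,\dots,J_k$ occur in this order.

\emph{Step 3: each $J_i$ has one element.} Let $J_i=\{j,\dots,j'\}$ and put
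\begin{align*}
M(u_i)=Z(\alpha_ju_i)\,\beta_j'\cdots\beta'_{j'-1}\,Z(\alpha_{j'}u_i).
\end{align*}
Consider the terms of \eqref{eq:identity} on an edge of the cube in direction $i$. On the right they are a nonzero multiple of the $(\varepsilon_{i-1},\varepsilon_{i+1})$ entry of $\beta'_{j-1}M(u_i)\beta'_{j'}$, where $\varepsilon_{i\pm1}$ are two of the fixed coordinates of the edge. On the left they are a combination of $\lambda^{u_i}$ and $\lambda^{-u_i}$. All four entries occur, so all entries of $M(u_i)$ are such combinations. If $j'>j$, the $(+,-)$ entry of $M(u_i)$ has leading exponent $1-2\alpha_{j'}$, which lies strictly between $-1$ and $1$. Hence $j'=j$. Thus $l=k$ and $f_i=u_i$.

\emph{Step 4: the isometry.} Comparing coefficients, the product $\prod_i(\beta_i')_{\varepsilon_i\varepsilon_{i+1}}/(\beta_i)_{\varepsilon_i\varepsilon_{i+1}}$ is independent of $\varepsilon$. Only its $i$th factor depends on both $\varepsilon_i$ and $\varepsilon_{i+1}$. So that factor is a function of $\varepsilon_i$ times a function of $\varepsilon_{i+1}$. This means that $\beta_i'=U_i\beta_iV_i$ for invertible real diagonal matrices $U_i,V_i$. Varying $\varepsilon_i$ alone shows that $V_{i-1}U_i$ is scalar.

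Therefore $\beta_i'=U_i\beta_iU_{i+1}^{-1}$ in $\PGL(2,\RR)$, with $U_{k+1}=U_1$. It follows that $g=E_i'U_iE_i^{-1}\in\PGL(2,\RR)$ is the same for $i=1,\dots,k+1$. Then $gL_i=L_i'$, and comparing $i=1$ with $i=k+1$ gives $g=ygx^{-1}$.
\end{proof}

To produce identities of the form \eqref{eq:identity} we use an elementary fact.

\begin{lemma}\label{lemma:sums}
Let $\lambda>1$, let $c_1,\dots,c_s\in\RR$, and let $e_1,\dots,e_s$ be integral linear forms on $\RR^n$. There are finitely many rational affine subspaces of $\RR^n$, on each of which $\sum_ic_i\lambda^{e_i}$ vanishes identically, that contain all the zeros of this sum in $\ZZ^n$.
\end{lemma}

\begin{proof}
Discard the terms with $c_i=0$. At a zero in $\ZZ^n$, split the sum into minimal vanishing subsums. We claim that the differences of the exponents within such a subsum are bounded. Otherwise take a sequence of counterexamples with the same set of indices, and shift the exponents so that the largest is $0$. Pass to a subsequence along which each exponent is constant or tends to $-\infty$. The constant exponents then give a proper vanishing subsum, a contradiction. So there are finitely many choices for the splitting and the differences. Each choice defines a rational affine subspace on which the sum vanishes.
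\end{proof}

\section{Proof of the main theorems}\label{sec:main}

The next proposition produces elements that are determined by their length.

\begin{proposition}\label{prop:key}
Let $\Gamma_1$ and $\Gamma_2$ have Galois gaps for the same $\sigma$ and $c$, with sets of lines $\LL_1$ and $\LL_2$ and a common period $\ell_0$. Let $h\in\Gamma_1$, and let $A_1,\dots,A_k\in\LL_1$ be distinct lines with $k\geq4$ and $A_k\neq hA_1$. Then there is $n\in\ZZ^k$ such that
\begin{align*}
x=x(n)=a_{A_1}^{n_1}\cdots a_{A_k}^{n_k}h
\end{align*}
is hyperbolic and has the following property. For every hyperbolic $y\in\Gamma_2$ with $\ell(y)=\ell(x)$, there is an isometry $g$ with $gxg^{-1}=y^{\pm1}$ and $gA_i\in\LL_2$ for all $i$.
\end{proposition}

\begin{proof}
\emph{Step 1: the defect is bounded.} The chain $(A_1,\dots,A_k;h)$ is reduced, so all coefficients in the expansion \eqref{eq:expansion} of $\tr x(n)$ are nonzero. So are their images under $\sigma$. We have $|\sigma(\lambda)|=\lambda^{\pm c}$, because $a_{A_i}$ has defect $0$. Hence, when all $n_i$ exceed some $n_0$, a single term dominates in $\tr x(n)$ and a single term dominates in $\sigma(\tr x(n))$. So $x(n)$ is hyperbolic and
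\begin{align*}
\ell(x(n))=\ell_0\sum_in_i+O(1),\qquad \ell^\sigma(x(n))=c\ell_0\sum_in_i+O(1).
\end{align*}
Thus $\Phi(x(n))\leq B$ for some $B$ independent of $n$.

\emph{Step 2: the choice of $n$.} Apply Lemma \ref{lemma:shapes} to $\Gamma_2$ and $B$. For a shape $(A_1',\dots,A_l';h')$ put $y(m)=a_{A_1'}^{m_1}\cdots a_{A_l'}^{m_l}h'$. For each shape and each sign, Lemma \ref{lemma:sums} applies to the equation $\tr x(n)=\pm\tr y(m)$. It gives finitely many rational affine subspaces of $\RR^k\times\RR^l$, on which the equation holds identically, and which contain its integral solutions. Choose $n$ with all $n_i>n_0$ outside the projections of those subspaces that do not project onto $\RR^k$.

\emph{Step 3: the isometry.} Let $y\in\Gamma_2$ have the same length as $x=x(n)$. Then it has the same defect, and the same trace up to sign. After conjugating in $\Gamma_2$ we may assume that $y=y(m)$ for one of the shapes. The point $(n,m)$ lies on one of our subspaces, which projects onto $\RR^k$ by the choice of $n$. So there is a rational linear map $f$ with $\tr x(n+u)=\pm\tr y(m+f(u))$ for all $u\in\RR^k$.

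Put $L_i=a_{A_1}^{n_1}\cdots a_{A_{i-1}}^{n_{i-1}}A_i$. Then $x(n+u)=a_{L_1}^{u_1}\cdots a_{L_k}^{u_k}x$, and this chain is reduced. In the same way $y(m+f(u))$ is a chain along lines of $\LL_2$ that ends in $y$. Lemma \ref{lemma:chains} gives an isometry $g$ with $gxg^{-1}=y^{\pm1}$ and $gL_i\in\LL_2$ for all $i$.

Since $\ell_0$ is a period of $\Gamma_2$, we have $ga_{L_i}g^{-1}\in\Gamma_2$. Finally $A_i=a_{L_1}^{-n_1}\cdots a_{L_{i-1}}^{-n_{i-1}}L_i$, so $gA_i\in\LL_2$.
\end{proof}

\begin{lemma}\label{lemma:pattern}
Let $\Gamma_1$ and $\Gamma_2$ have Galois gaps, with sets of lines $\LL_1$ and $\LL_2$. The set $\Omega$ of isometries $g$ with $g\LL_1\subseteq\LL_2$ is a finite union of cosets $\Gamma_2g$. There is a finite set $\mathcal{F}\subseteq\LL_1$ such that $g\mathcal{F}\subseteq\LL_2$ implies $g\in\Omega$.
\end{lemma}

\begin{proof}
Fix distinct $A,A'\in\LL_1$. They have no common endpoint, so they cross or have a common perpendicular, and the pair has finite stabilizer. By cocompactness and local finiteness, the pairs in $\LL_2$ congruent to $(A,A')$ form finitely many $\Gamma_2$--orbits. So the isometries $g$ with $gA,gA'\in\LL_2$ form finitely many cosets $\Gamma_2g$. Let $\mathcal{F}$ consist of $A$, $A'$ and, for each of these cosets not contained in $\Omega$, one line of $\LL_1$ that it fails to carry into $\LL_2$.
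\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

By Lemma \ref{lemma:pattern}, the monoid $\Omega$ of isometries $g$ with $g\LL\subseteq\LL$ is a finite union of cosets of $\Gamma$. Right multiplication by an element of $\Omega$ is an injective map of the finite set $\Gamma\backslash\Omega$ to itself. It is therefore bijective, so $\Omega$ is a group. Thus $\Omega=W$, and $\Gamma$ has finite index in $W$. One implication is now Theorem \ref{thm:sunada}.

For the other, let $M$ be a closed orientable Riemannian manifold isospectral to $\Gamma\backslash\HH^2$. By Theorem \ref{thm:huber}, $M=\Lambda\backslash\HH^2$ for a torsion free cocompact Fuchsian group $\Lambda$ with the same primitive length spectrum as $\Gamma$.

\emph{Step 1: $\Lambda$ is conjugate into $W$.} The defect of an element depends only on its length. So $\Lambda$ has a Galois gap for the same $\sigma$ and $c$, with some set of lines $\LL_2$, and $\Gamma$ and $\Lambda$ have a common period. Apply Proposition \ref{prop:key} to $\Gamma$ and $\Lambda$, with $h=1$ and with lines $A_i$ that include the set $\mathcal{F}$ of Lemma \ref{lemma:pattern}. Some element of $\Lambda$ has the same length as $x$, so we obtain an isometry $g$ with $g\LL\subseteq\LL_2$.

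Replacing $\Lambda$ by $g^{-1}\Lambda g$, we may assume that $\LL\subseteq\LL_2$. By Lemma \ref{lemma:pattern}, $\Gamma$ then lies in finitely many cosets of $\Lambda$. So the two lattices are commensurable. Hence $\LL_2=\LL$, and $\Lambda\leq W$.

\emph{Step 2: $\Lambda$ is almost conjugate to $\Gamma$.} Let $\pi$ be the difference of the permutation characters of $W$ on $W/\Gamma$ and on $W/\Lambda$. Let $\Delta$ be the orientation preserving subgroup of $W$. Both characters vanish outside $\Delta$. As a $\Delta$--set, $W/\Gamma$ is a union of $[W:\Delta]$ orbits whose stabilizers are conjugate to $\Gamma$ in $W$, and similarly for $\Lambda$. So \eqref{eq:count} gives
\begin{align}\label{eq:zero}
\sum_{[y]:\ \ell(y)=\ell}\ell(y_0)\,\pi(y)=0\qquad\text{for every }\ell>0,
\end{align}
where $[y]$ runs over hyperbolic conjugacy classes of $\Delta$.

Let $N\leq\Gamma\cap\Lambda$ be a normal subgroup of finite index in $W$, and let $\ell_0$ be a period of $N$. Let $h\in\Delta$ be arbitrary. Apply Proposition \ref{prop:key} with $\Gamma_1=\Gamma_2=\Delta$, with this $h$, and with lines $A_i$ that include the set $\mathcal{F}$ of Lemma \ref{lemma:pattern} for this pair of groups. We obtain a hyperbolic $x\in Nh$ such that every $y\in\Delta$ of the same length is conjugate to $x^{\pm1}$ in $W$.

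The function $\pi$ is constant on cosets of $N$ and is invariant under conjugation and inversion. So $\pi(y)=\pi(h)$ for all these $y$. Now \eqref{eq:zero} with $\ell=\ell(x)$ gives $\pi(h)=0$. Thus $\pi=0$. \qed

\subsection{Proof of Theorem \ref{thm:A}}

By Theorem \ref{thm:gap}, $\Gamma$ has a Galois gap, and $W(q,r)$ preserves $\LL$. So the group $W$ of Theorem \ref{thm:C} contains $W(q,r)$ with finite index. By Singerman's classification \cite{Singerman}, $\Delta(2,q,r)$ is a maximal Fuchsian group unless $q=r$, $q=2r$ or $r=2q$. In these three cases no integer $j$ satisfies (H1) and (H2). Hence $W$ and $W(q,r)$ have the same orientation preserving subgroup, and so they are equal. Theorem \ref{thm:C} now applies. \qed

\subsection{Proof of Theorem \ref{thm:B}}

Let $\Gamma$ be normal in $\Delta(2,q,r)$. Its only conjugates in $W(q,r)$ are $\Gamma$ and its mirror image $\Gamma'$. If $\Lambda$ is almost conjugate to $\Gamma$, then every element of $\Lambda$ fixes a coset of $\Gamma$, so $\Lambda\subseteq\Gamma\cup\Gamma'$. A group is not the union of two proper subgroups, so $\Lambda$ lies in $\Gamma$ or in $\Gamma'$. The indices are equal, so $\Lambda=\Gamma$ or $\Lambda=\Gamma'$. By Theorem \ref{thm:A} the surface $\Gamma\backslash\HH^2$ is spectrally rigid.

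For the second assertion let $q\leq r$, and write $q=ad$ and $r=bd$ with $d=\gcd(q,r)$. Let $\phi$ be Euler's function and let $\omega(b)$ be the number of primes dividing $b$. If $r>42$, the integers $j=1+id$ with $1\leq i\leq b/7$ satisfy (H2). By inclusion and exclusion, at least $\lfloor b/7\rfloor\phi(b)/b-2^{\omega(b)}$ of them are prime to $r$. This is positive for large $b$. So $a$ and $b$ are bounded over the types that are not admissible, and it suffices to treat fixed $a,b$ and large $d$.

The types with $b\leq2$ have been excluded, as have those with $(a,b)=(1,4)$ and $d$ odd. If $(a,b)=(3,4)$, exchange $q$ and $r$. We may then assume that $b\geq3$, and that $d$ is even if $b=4$.

The group $V$ of units modulo $r$ that are congruent to $1$ modulo $d$ has order $\phi(r)/\phi(d)\geq\phi(b)\geq2$. Its order is $2$ only if $b=3$, or if $b=6$ and $d$ is odd. In those cases $V$ does not contain $1+r/2$. So $V$ always contains a class $1+id$ with $0<|i|\leq(b-1)/2$. Then $j=|1+id|$ satisfies (H1), and
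\begin{align*}
d-1\leq j\leq\frac r2-\frac d2+1 .
\end{align*}
Since $r/q=b/a$ is fixed, (H2) holds for large $d$. \qed

\section{Applications to spectral rigidity}\label{sec:applications}

\subsection{Triangular and square maps}

\begin{proof}[Proof of Corollary \ref{cor:types}]
For $q=3$ and $q=4$, condition (H1) only asks that $j$ be prime to $r$. For $q=3$ we need $1<j<r/6$. Take $j=2$ if $r>12$ is odd, $j=3$ if $r>18$ is prime to $3$, and $j=5$ if $r>30$ is prime to $5$. If $r=30t$ with $t\geq2$, take a prime $j$ strictly between $5t/2$ and $5t$. This leaves only the listed values.

For $q=4$ we need $1<j<r/4$. The choices $j=2,3,5$ now work for $r>8$, $r>12$ and $r>20$ respectively, when they are prime to $r$. For $r=30$ take $j=7$, and treat larger multiples of $30$ as before. Again only the listed values remain, and Theorem \ref{thm:B} applies.
\end{proof}

\subsection{Classical curves}

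\begin{proof}[Proof of Corollary \ref{cor:curves}]
A Galois cover of the sphere branched over three points with indices $2,q,r$ is a Platonic surface of type $\{q,r\}$. The cover $X(N)\to X(1)$ is Galois with indices $2,3,N$. The group $(\ZZ/n)^2\rtimes S_3$ acts on the Fermat curve of degree $n$, and the quotient map has indices $2,3,2n$. On the curve $y^2=x^{2g+2}-1$, the lifts of the dihedral symmetries of the $(2g+2)$nd roots of unity form a group of order $8g+8$, and the quotient map has indices $2,4,2g+2$. Now apply Corollary \ref{cor:types}.
\end{proof}

\subsection{Covers without symmetry}

Theorem \ref{thm:A} also gives rigidity for covers that are as far as possible from being normal.

\begin{corollary}
Let $\{q,r\}$ be admissible, and let $\Gamma$ be a torsion free subgroup of index $n\geq7$ in $\Delta=\Delta(2,q,r)$. If $\Delta$ acts on $\Delta/\Gamma$ as the full alternating or symmetric group, then $\Gamma\backslash\HH^2$ is spectrally rigid.
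\end{corollary}

\begin{proof}
The permutation character of $\Delta$ on $\Delta/\Gamma$ is $1+\psi$ with $\psi$ irreducible. Let $\Lambda$ be almost conjugate to $\Gamma$ in $W(q,r)$, and let $\chi$ be the permutation character of $\Delta$ on $\Delta/\Lambda$. Writing a prime for conjugation by a reflection, we have $\chi+\chi'=2+\psi+\psi'$. So $\chi$ is $1+\psi$ or $1+\psi'$. After conjugating $\Lambda$ by a reflection if necessary, the actions of $\Delta$ on $\Delta/\Gamma$ and $\Delta/\Lambda$ have the same kernel. For $n\geq7$, the subgroups of index $n$ in the alternating or symmetric group of degree $n$ are the point stabilizers. Hence $\Lambda$ is conjugate to $\Gamma$, and Theorem \ref{thm:A} applies.
\end{proof}

\begin{remark}
The groups $\Delta(2,n,n)$ and $\Delta(2,n,2n)$ have finite index in $\Delta(2,4,n)$ and $\Delta(2,3,2n)$ respectively. So for all but finitely many $n$, Theorem \ref{thm:A} still describes the manifolds isospectral to a Platonic surface of type $\{n,n\}$ or $\{n,2n\}$. Only the step from almost conjugacy to conjugacy is missing. For an arithmetic group, on the other hand, $\ell^\sigma$ is either identically $\ell$ or identically $0$, so there is no Galois gap. The surfaces treated here are thus all non-arithmetic, and are disjoint from those of \cite{KM}.
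\end{remark}

\end{document}
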